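\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}

\title{Arithmetic surjectivity without pseudo-sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct projective families over global function fields which have
rational points in all fibers, over all finite extensions, but contain no
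rationally connected subfamily. Assuming finiteness of Tate--Shafarevich
groups, we do the same over number fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to B$ be a proper morphism of varieties over a field $K$. It is
\emph{arithmetically surjective} if $X(L)\to B(L)$ is onto for every finite
extension $L/K$. A \emph{pseudo-section} of $f$ is a closed subvariety of
$X$, defined over $K$ and dominating $B$, whose reduced geometric generic
fiber is irreducible and rationally connected. A point counts as rationally
connected, and no separability is required.

When $K$ is the function field of a complex curve, arithmetic surjectivity
forces a pseudo-section, by a theorem of Graber, Harris, Mazur and Starr
\cite[Theorem 1.3]{ghms}. They asked whether this remains true over number
fields (see \cite{ghms-abel}, \cite{ghms-jumps}). The question makes sense
over every global field. We answer it in the negative: unconditionally in
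odd characteristic, and in characteristic zero under the standard conjecture
\begin{itemize}
\item[(F)] for every elliptic curve $E$ over a number field, the
$2$-primary part of the Tate--Shafarevich group $\Sha(E)$ is finite.
\end{itemize}

\begin{thm}
\label{thm:main}
Let $K_0$ be a global field of characteristic different from $2$. If $K_0$
is a number field, assume {\rm (F)}. There exist a finite extension
$K/K_0$, a smooth projective curve $B$ of genus $2$ over $K$ and a
projective morphism $f:X\to B$, with geometrically integral fibers, such
that
\begin{enumerate}
\item $X(L)\to B(L)$ is surjective for every finite extension $L/K$;
\item $f$ has no pseudo-section.
\end{enumerate}
\end{thm}

The fibers of $f$ are twists of one fivefold, which is fibered in products
of Kummer surfaces over an elliptic curve. The same fivefold shows that the
theorem of \cite{ghms} fails over $\bar\F_p$ (Corollary~\ref{coro:fp}).

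\section{Kummer surfaces}
\label{sect:kummer}

We fix $M=(\Z/2)^2$ and a nonzero $\tau\in M$, and put
$$
G=(M\times M)/\langle(\tau,\tau)\rangle\simeq(\Z/2)^3 .
$$
Let $\chi_1,\chi_2:G\to M/\langle\tau\rangle=\Z/2$ be the characters given
by the two projections. Complete them to a basis $\chi_1,\chi_2,\chi_3$ of
the character group. The characteristic exponent of the ground field is
denoted by $p$, and is always odd.

In this section $\Omega$ is algebraically closed, and $E_1,E_2$ are elliptic
curves over $\Omega$, not both supersingular, with identifications
$E_i[2]=M$. The group $G$ acts by translations on
$$
A=(E_1\times E_2)/\langle(\tau,\tau)\rangle
\qquad\text{and on}\qquad R=A/\pm1 .
$$

\begin{lemm}
\label{lemm:kummer}
The surface $R$ has no $G$-fixed point and no $G$-stable irreducible
rational curve. It is not rationally dominated by a smooth projective
variety whose Picard number equals its second Betti number. In particular,
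it is not uniruled.
\end{lemm}

\begin{proof}
A nonzero $a\in G$ fixes $\pm x$ if and only if $2x=a$. Thus stabilizers
have order at most $2$, and $G$ acts faithfully on every stable curve. But
$(\Z/2)^3$ does not embed into ${\rm PGL}_2(\Omega)$.

The minimal resolution $\tilde R$ is a K3 surface of Picard number
$16+\rho(A)\le 20$, so $\Br(\tilde R)[2^\infty]$ has infinite exponent.
A dominant rational map from a variety $V$ as in the statement is a morphism
$U\to\tilde R$, where $V\setminus U$ has codimension at least $2$. By purity,
$\Br(U)[2^\infty]=\Br(V)[2^\infty]$, which is finite. The kernel of
$\Br(\tilde R)\to\Br(U)$ is killed by the degree of any closed point of the
generic fiber of $U\to\tilde R$. This is a contradiction. For the last claim
take for $V$ the product of $\PP^1$ and a curve.
\end{proof}

For a smooth projective $V$ over $\Omega$, let $V_n$ be its normalization in
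$\Omega(V)^{1/p^n}$. This is a Frobenius twist of $V$, and $V_n\to V$ is a
universal homeomorphism.

\begin{lemm}
\label{lemm:section}
Let $B'\to B$ be a connected \'etale $G$-cover of smooth projective
varieties over $\Omega$. If $(R\times B')/G\to B$ has a pseudo-section, then
for some $n$ there is a $G$-equivariant rational map
$B'_n\dashrightarrow R$.
\end{lemm}

\begin{proof}
Put $F=\Omega(B)$ and let $Z\subset R_{\bar F}$ be the reduced geometric
generic fiber of the pseudo-section. It is stable under the action of
${\rm Aut}(\bar F/F)$ twisted by the surjection onto $G$. Suppose that
$\dim Z>0$. Since $R$ is not uniruled, the projection $Z\to R$ is not
dominant. Hence $Z$ comes from a rational curve in $R$, which is
$G$-stable. This contradicts Lemma~\ref{lemm:kummer}. So $Z$ is a point,
defined over some $\Omega(B')^{1/p^n}$, and it gives the map.
\end{proof}

\begin{lemm}
\label{lemm:cup}
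Assume that $E_1$ and $E_2$ are not isogenous. Let $B'\to B$ be a connected
\'etale $G$-cover of smooth projective curves, and regard $\chi_1,\chi_2$ as
classes in $H^1(B,\Z/2)$. If there is a $G$-equivariant morphism $B'\to R$,
then $\chi_1\cup\chi_2=0$.
\end{lemm}

\begin{proof}
The morphism is nonconstant, by Lemma~\ref{lemm:kummer}. It descends to
$$
B\to R/G=(F_1\times F_2)/\pm1,\qquad F_i=E_i/M .
$$
Let $\nu:C\to B$ be the normalized pullback of the double cover
$F_1\times F_2\to R/G$; it may be disconnected. The maps $u_i:C\to F_i$
change sign under the involution of $C$. Away from finitely many points,
$R\to R/G$ is a $G$-torsor whose pullbacks to $B$ and to $F_1\times F_2$ are
$B'$ and $A$. Therefore $\nu^*\chi_i=u_i^*\epsilon_i$, where $\epsilon_i$ is
the class of the cover $E_i/\langle\tau\rangle\to F_i$.

Lift $\chi_i$ and $\epsilon_i$ to $x_i\in H^1(B,\Z_2)$ and
$e_i\in H^1(F_i,\Z_2)$. Then
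$$
z_i=\tfrac12(\nu^*x_i+u_i^*e_i)\in H^1(C,\Z_2).
$$
The invariant classes $\nu^*x_i$ are orthogonal to the anti-invariant classes
$u_j^*e_j$. Also $u_1^*e_1\cdot u_2^*e_2=0$, because $u_{2*}u_1^*$ is induced
by a homomorphism between $F_1$ and $F_2$. It follows that
$z_1\cdot z_2=\frac12\,x_1\cdot x_2$. Thus $x_1\cdot x_2$ is even.
\end{proof}

\begin{rem}
The last computation is familiar from the theory of Prym varieties.
Obstructions to sections coming from non-algebraic integral classes were
used for pencils of Enriques surfaces in \cite{os}.
\end{rem}

\section{The family}
\label{sect:family}

Let $X(4)\simeq\PP^1$ be the modular curve of full level $4$ over
$\Z[\frac12,\sqrt{-1}]$ and $\cE\to X(4)$ the universal generalized elliptic
curve \cite{dr}. The level structure identifies the $2$-torsion of $\cE$
with $M$, so that $M\times\{\pm1\}$ acts on $\cE$. The fiber over a cusp is a
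N\'eron $4$-gon. The $2$-torsion of its identity component is a line
$D\subset M$, which we call the line of the cusp. All three lines occur.

Let $\lambda$ be a non-cuspidal point of $X(4)$ over a local field of odd
residue characteristic. If it meets no cusp, then $\cE_\lambda$ has good
reduction. If it meets a cusp with multiplicity $e>0$, then $\cE_\lambda$ is
a Tate curve of type $I_{4e}$, whose subgroup $\mu_2$ is the line of the cusp.

Over the algebraic closure of the prime field of $K_0$, choose:
\begin{itemize}
\item six distinct elements $a_j,a_j'$, $j=1,2,3$, with $a_j=j-1$ and
$a_j'=a_j+16$ in characteristic zero; they define the curve
$$
B:\ y^2=f_1f_2f_3,\qquad f_j=(x-a_j)(x-a_j');
$$
\item an elliptic curve $T$ with complex multiplication, with origin $O$,
which is not an isogeny factor of the Jacobian of $B$;
\item non-cuspidal points $\lambda_1,\lambda_2\in X(4)$ such that
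$\cE_{\lambda_1}$ and $\cE_{\lambda_2}$ are neither isogenous nor
supersingular.
\end{itemize}
Choose also a set $\Pi$ of fourteen odd primes different from $p$, labeled
$$
\ell^\beta_0,\quad \ell^\beta_{i,D}\qquad
(\beta=1,2;\ \ i=1,2;\ \ D\subset M\text{ a line}).
$$
Let $K/K_0$ be a finite extension such that $T(K)$ is infinite and the
following are defined over $K$: the above data, the endomorphisms of $T$, the
points of $T[\ell]$ for $\ell\in\Pi$, $\sqrt{-1}$, and the square roots of
all differences of roots of $f_1f_2f_3$. Let $k_0$ be $K$ in characteristic
zero, and the constant field of $K$ otherwise. Write $K^{\rm perf}$ for the
perfect closure of $K$, and $T[\ell]^*=T[\ell]\setminus\{O\}$.

\begin{lemm}
\label{lemm:phi}
There exist morphisms $\varphi^\beta_i:T\to X(4)$ over $k_0$, for
$\beta,i\in\{1,2\}$, with the following properties.
\begin{enumerate}
\item $\varphi_i^\beta(O)=\lambda_i$.
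\item $\varphi^\beta_i$ maps $T[\ell_0^\beta]^*$ to a cusp with line
$\langle\tau\rangle$ and $T[\ell^\beta_{i,D}]^*$ to a cusp with line $D$,
and is unramified at these points. It maps $T[\ell^\beta_{3-i,D}]^*$ to
$\lambda_i$.
\item For every geometric point $t$ of $T$ there is a $\beta$ such that
$\varphi_1^\beta(t)$ and $\varphi_2^\beta(t)$ are neither cuspidal nor
supersingular. If $t\in T(K^{\rm perf})$, one can choose $\beta$ so that, in
addition, the two elliptic curves are not geometrically isogenous.
\end{enumerate}
\end{lemm}

\begin{proof}
By Riemann--Roch, a morphism $T\to\PP^1$ can be prescribed on any finite
subscheme. Choose $\varphi^1_i$ satisfying (1) and (2), and equal to
$\lambda_i$ on the $\ell$-torsion for the seven primes with upper index $2$.
Let $\Sigma$ be the set of points at which (3) fails with $\beta=1$.

We claim that $\Sigma$ is a finite set of closed points of $T$ over $k_0$.
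Only the isogeny condition needs an argument. By (2), there is a
$t_0\in T(k_0)$ where $\varphi^1_1$ is cuspidal and $\varphi^1_2$ is not.
In characteristic zero, Siegel's theorem shows that all but finitely many
$t\in T(K)$ meet $t_0$ at some place outside any given finite set. In positive
characteristic, every $t\in T(K^{\rm perf})\setminus T(k_0)$ meets $t_0$ at
some place. At such a place one curve has multiplicative reduction and the
other has good reduction, so they are not isogenous.

The set $\Sigma$ avoids the $\ell$-torsion for the primes with upper index
$2$. Hence we can choose $\varphi_i^2$ satisfying (1) and (2), and equal to
$\lambda_i$ on $\Sigma$.
\end{proof}

Let $\cE_i^\beta\to T$ be the pullback of $\cE$ by $\varphi_i^\beta$. Put
$$
Y_\beta=(\cE_1^\beta\times_T\cE_2^\beta)/\langle(\tau,\tau),-1\rangle,
\qquad Y=Y_1\times_TY_2 .
$$
These quotients commute with base change, since $p$ is odd. The fivefold $Y$
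is projective and flat over $T$, with geometrically integral generic fiber,
so it is geometrically integral. The group $G$ acts on each $Y_\beta$, and
diagonally on $Y$.

Let $B'\to B$ be the $G$-cover for which $\chi_1,\chi_2,\chi_3$ correspond to
the square roots of
$$
f_1,\qquad (x-a_1)(x-a_2),\qquad f_2 .
$$
It is \'etale and geometrically connected. We have $\chi_1\cup\chi_2\ne0$ on
the geometric curve, because the sets $\{a_1,a_1'\}$ and $\{a_1,a_2\}$ have
exactly one element in common. Our family, over $K$, is
$$
f:X=(Y\times B')/G\to B .
$$

\begin{prop}
\label{prop:no}
The morphism $f$ has no pseudo-section.
\end{prop}

\begin{proof}
Since $T$ contains no rational curves, the geometric generic fiber of a
pseudo-section maps to a single point $t$ of $T$, which is purely inseparable
over $K(B)$. No curve $B_n$ dominates $T$, so $t\in T(K^{\rm perf})$. Choose
$\beta$ as in Lemma~\ref{lemm:phi}(3). The geometric fiber of $Y_\beta$ over
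$t$ is a surface $R$ as in Section~\ref{sect:kummer}, with non-isogenous
$E_1,E_2$. The image of our pseudo-section is a pseudo-section of
$(R\times B')/G\to B$ over $\bar K$. Lemma~\ref{lemm:section} gives an
equivariant morphism $B_n'\to R$. This contradicts Lemma~\ref{lemm:cup},
applied to $B_n'\to B_n$.
\end{proof}

For $b\in B(L)$, the fiber of $B'$ over $b$ defines a class
$\alpha_b\in H^1(L,G)$, and $X_b$ is the twist of $Y$ by $\alpha_b$. We call
a class in $H^1(L,G)$ \emph{locally cyclic} if it maps every decomposition
group onto a group of order at most $2$.

\begin{lemm}
\label{lemm:cyclic}
For every finite extension $L/K$ and every $b\in B(L)$, the class
$\alpha_b$ is locally cyclic.
\end{lemm}

\begin{proof}
Archimedean places of $L$ are complex; we ignore them from now on. The local
class at $v$ is a locally constant function on $B(L_v)$. So we may assume
that $b=(x,y)$ with $y\in L_v^\times$.

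Let $v$ be odd, and let $a$ be a root of $f_1f_2f_3$ for which $h=v(x-a)$ is
maximal. For any other root $a'$ we have $v(x-a')=\min(h,v(a-a'))$, and
$a-a'$ is a square. If $h$ is even, all $x-a'$ have even valuation, and the
class is unramified. If $h$ is odd, each $x-a'$ is a square or $x-a$ times a
square. In both cases the class is cyclic.

Let $v\mid2$. Then $f_j(x)=(x-a_j)^2(1-16/(x-a_j))$ is a square unless
$|x-a_j|_v\le|4|_v$, which happens for at most one $j$. The product of the
$f_j(x)$ is a square, so all three are squares. Thus $\chi_1$ and $\chi_3$
vanish on the decomposition group.
\end{proof}

It remains to establish the following.

\begin{thm}
\label{thm:twist}
Let $L$ be a global field containing $k_0$ such that $T(L)$ is infinite. If
$L$ is a number field, assume {\rm (F)}. Then the twist of $Y$ by any locally
cyclic class $\alpha\in H^1(L,G)$ has an $L$-point.
\end{thm}

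\section{Selmer groups}
\label{sect:selmer}

Let $L$ and $\alpha$ be as in Theorem~\ref{thm:twist}, and fix $P\in T(L)$ of
infinite order. Using a splitting of $M\times M\to G$, lift $\alpha$ to a
pair $\alpha_1,\alpha_2\in H^1(L,M)$. We will choose a multiple of $P$ which
meets prescribed cusps at suitable places. This requires control of the
order $o_w$ of the reduction of $P$ at a place $w$.

\begin{lemm}
\label{lemm:order}
There exist arbitrarily large integers $k_\ell$, $\ell\in\Pi$, with the
following property. Say that $w$ has \emph{type} $\ell$ if
$v_\ell(o_w)=k_\ell$ and $v_{\ell'}(o_w)<k_{\ell'}$ for all other
$\ell'\in\Pi$. Then for every $\ell\in\Pi$, every finite Galois $2$-extension
$L'/L$ and every $\sigma\in\Gal(L'/L)$, infinitely many places of type $\ell$
have Frobenius conjugate to $\sigma$.
\end{lemm}

\begin{proof}
Let $\Gamma_\ell$ be the Galois group of the field generated over $L$ by all
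$\ell$-power division points of $P$. Since $T[\ell]\subset T(L)$, it is a
pro-$\ell$ group. A choice of compatible division points realizes it as a
group of affine maps $x\mapsto gx+u$ of the Tate module $N_\ell$ of $T$. The
linear parts commute, since $T$ has complex multiplication over $L$.

If $\det(g-1)\neq0$, such a map $\gamma$ has a unique fixed point
$x_\gamma\in N_\ell\otimes\Q_\ell$. Let $\ell^{\kappa(\gamma)}$ be its order
modulo $N_\ell$. The function $\kappa$ is locally constant on this open
subset of $\Gamma_\ell$. For the Frobenius $\gamma$ at a good place $w$,
Kummer theory identifies the $\ell$-primary part of the group of points of
$T$ over the residue field with $N_\ell/(g-1)N_\ell$, and the component of
$P$ with $u$. Hence $\kappa(\gamma)=v_\ell(o_w)$. Fix one such $\gamma$.

The group $\Gamma_\ell$ contains a nonzero translation $z$. Otherwise it is
abelian, and so fixes $x_\gamma$. A nonzero multiple of $P$ would then be
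infinitely $\ell$-divisible in $T(L)$, contrary to the Mordell--Weil theorem.
For $m=\ell^n$, the fixed point of $z\gamma^m$ is
$x_\gamma+(1-g^m)^{-1}z$. As $g^m\to1$, we see that $\kappa$ is unbounded.
Let $k_\ell$ be any value of $\kappa$ exceeding $\kappa(\gamma)$.

The groups $\Gal(L'/L)$ and $\Gamma_\ell$, $\ell\in\Pi$, have pairwise
coprime orders. The compositum therefore has their product as Galois group,
and Chebotarev's theorem applies.
\end{proof}

\begin{rem}
For a general theorem on prescribing $v_\ell(o_w)$ over number fields see
\cite{perucca}. Choosing Frobenius so as to control the primary components
of a point, and then multiplying by an integer to reach a given target, is
a technique used for curves in abelian varieties in \cite{bt}.
\end{rem}

For $F=L$ or $L_v$ we write $H^1(F,M)=F^\times\otimes M$. The local pairing
is
$$
\langle a\otimes m,a'\otimes m'\rangle_v=(a,a')_v\,\omega(m,m')\in\Z/2,
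$$
where $(\ ,\ )_v$ is the Hilbert symbol and $\omega$ is the nonzero
alternating form on $M$. The local pairings of two global classes add up to
zero. Let $E$ be the quadratic twist of some $\cE_\lambda$ by $d$. The image
of the Kummer map $\delta:E(L_v)\to H^1(L_v,M)$ is isotropic.

\begin{lemm}
\label{lemm:local}
We have $\delta(m)=d\otimes m$ for $m\in E[2]=M$. For odd $v$, the Kummer
image is
\begin{itemize}
\item $d\otimes M$, if $d$ is not a square in $L_v$;
\item the unramified subgroup, if $E$ has good reduction;
\item $L_v^\times\otimes D$, if $d$ is a square and $\lambda$ meets a cusp
with line $D$.
\end{itemize}
For every $v$ and fixed $d$, the Kummer image is a locally constant function
of $\lambda$.
\end{lemm}

\begin{proof}
The Galois group acts on $E[4]$ through the quadratic character of $d$, which
gives the formula. For odd $v$ the image has order $4$, and the first case
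follows. The second is standard. In the third, $\delta$ sends the point with
Tate parameter $z$ to $z\otimes m$, where $m$ generates $D$. Finally, the
torsors attached to one of the finitely many local classes form a smooth
proper family in $\lambda$, so their solubility is an open and closed
condition.
\end{proof}

In positive characteristic we will need the following condition on an
elliptic curve $E/L$ and a class $\xi\in H^1(L,E[2])$. Degrees are taken over
the constant field of $L$.
\begin{itemize}
\item[$(*)$] At one place $w_0$, of degree $2$ modulo $4$, the reduction is
split of type $I_n$ with $n\equiv4\bmod8$, and $\xi$ is ramified. At every
other bad place, either the reduction is split of type $I_n$ with
$n\equiv4\bmod8$ and $\xi$ is unramified, or it is nonsplit of type $I_n$
with $4\mid n$, or it is of type $I_n^*$ with $4\mid n$.
\end{itemize}

\begin{prop}
\label{prop:selmer}
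There is a $t\in T(L)$, with all $\varphi_i^\beta(t)$ non-cuspidal, such that
for each $\beta$ there exist $c,d\in L^\times$ with the following property.
For $i=1,2$, let $E_i$ be the twist of $\cE_{\varphi_i^\beta(t)}$ by $d$, and
put $\xi_i=\alpha_i+c\otimes\tau$. Then the $2$-Selmer group of $E_i$ has
dimension $3$ and
$$
\Sel_2(E_i)=(d\otimes M)\oplus\langle\xi_i\rangle .
$$
In positive characteristic, $(E_i,\xi_i)$ satisfies $(*)$.
\end{prop}

\begin{proof}
Let $S$ be the set of places which divide $2$ or at which $\alpha$ is
ramified. As $\alpha$ is locally cyclic, for $v\in S$ we can choose a
nonsquare $d_v\in L_v^\times$ such that $\alpha_1,\alpha_2$ restrict into
$d_v\otimes M$. For $v\in S$, let $\Lambda_{i,v}$ be the Kummer image of the
twist of $\cE_{\lambda_i}$ by $d_v$. For $v\notin S$, let $\Lambda_{i,v}$ be
the unramified subgroup. Given a finite set $W$ of places outside $S$, each
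marked by a line $D_w$, let $\Sel_i(W)$ be the finite group of global classes
lying in $L_w^\times\otimes D_w$ for $w\in W$ and in $\Lambda_{i,v}$ for
$v\notin W$. All these local conditions are isotropic.

Apply Lemma~\ref{lemm:order}, taking $k_\ell$ so large that $\ell^{k_\ell-1}$
kills the $\ell$-primary part of $T(L_v)$ for all $v\mid2$. The auxiliary
places below will be distinct and will avoid the following finite sets: $S$;
the places dividing a prime of $\Pi$; those where $T$ or some
$\varphi_i^\beta$ has bad reduction; those where some $\lambda_i$ meets a
cusp. In positive characteristic we regard $P$ as a map from the curve of $L$
to $T$, and also avoid the places where its ramification index exceeds its
inseparable degree.

\

We first choose auxiliary places, for each $\beta$ separately. Let $L_S$ be
the maximal abelian extension of $L$ of exponent $2$ unramified outside $S$.
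It is finite, and class field theory gives
\begin{equation}
\label{eqn:cft}
\Gal(L_S/L)=\A_L^\times\Big/L^\times\A_L^{\times2}\prod_{v\notin S}
\mathcal O_v^\times .
\end{equation}
Choose a place $w_0$ of type $\ell_0^\beta$ which splits in $L_S$. In
positive characteristic we also require $\deg w_0\equiv2\bmod4$. To achieve
this, let $L'$ be the compositum of $L_S$ and the constant extension of
degree $4$, and prescribe as Frobenius the square of an element of
$\Gal(L'/L)$ which has order $4$ on the constants. By \eqref{eqn:cft}, there
is a $c\in L^\times$ which is a square at all $v\in S$ and has odd valuation
exactly at $w_0$. Mark $w_0$ by $\langle\tau\rangle$. Both $\alpha_i$ vanish
at $w_0$, so $\xi_i\in\Sel_i(\{w_0\})$. The class $\xi_i$ is ramified at
$w_0$ and at no other place outside $S$.

Suppose that $\Sel_i(W)$ contains $\xi_i$ and a class
$\eta\notin\langle\xi_i\rangle$. View both as homomorphisms from the Galois
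group to $M$. There exist $\sigma$ and a line $D$ with $\xi_i(\sigma)\in D$
and $\eta(\sigma)\notin D$. Otherwise $\eta(\sigma)\in\{0,\xi_i(\sigma)\}$
for all $\sigma$, and the Galois group would be the union of the proper
subgroups $\ker\eta$ and $\ker(\eta-\xi_i)$. Choose a new place $w$ of type
$\ell^\beta_{i,D}$ with Frobenius $\sigma$ in the field cut out by $\xi_i$
and $\eta$, and mark it by $D$. We claim that
$$
\Sel_i(W\cup\{w\})=\{\theta\in\Sel_i(W)\ :\ \theta(\Fr_w)\in D\}.
$$
Indeed, let $\theta$ lie in the left side, so that $\theta_w=a\otimes m$ with
$m$ generating $D$. It is orthogonal to $\eta$ at all places other than $w$,
hence also at $w$. Now $\eta_w=u\otimes m'$, with $u$ a nonsquare unit and
$m'\notin D$. So $a$ has even valuation, and $\theta$ is unramified at $w$.
This proves the claim.

The new group contains $\xi_i$ but not $\eta$. Repeating, we obtain marked
sets $W_1,W_2$ with $W_1\cap W_2=\{w_0\}$ and
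$\Sel_i(W_i)=\langle\xi_i\rangle$.

\

Next we choose $t$, once for both values of $\beta$. Put
$$
t=NP,\qquad N=N'\prod_{\ell\in\Pi}\ell^{k_\ell-1},
$$
where $N'$ is prime to $\Pi$ and sufficiently divisible. At an auxiliary
place of type $\ell$, the reduction of $t$ has order $\ell$, so it agrees
with the reduction of a point of $T[\ell]^*$. At places $v\mid2$, the point
$t$ is as close to $O$ as we wish, since $T(L_v)$ has an open pro-$2$
subgroup. There are infinitely many choices of $N'$, so we may assume that
no $\varphi_i^\beta(t)$ is a cusp.

Fix $\beta$ again. By Lemma~\ref{lemm:phi}(2), at $w\in W_i$ the point
$\varphi_i^\beta(t)$ meets a cusp with line $D_w$, and at
$w\in W_{3-i}\setminus\{w_0\}$ it meets no cusp. In positive characteristic,
the multiplicity at $w\in W_i$ is the ramification index of
$\varphi_i^\beta\circ[N]\circ P$. This is a power of $p$, hence odd.

\

Finally we choose $d$. Let $Z$ be the finite set of places outside
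$S\cup W_1\cup W_2$ where $\varphi_1^\beta(t)$ or $\varphi_2^\beta(t)$ meets
a cusp, and put $S'=S\cup W_1\cup W_2\cup Z$. Consider the id\`ele which is
$d_v$ at $v\in S$, a nonsquare unit at $v\in Z$, and $1$ elsewhere. By
\eqref{eqn:cft} for $S'$, its class is the Frobenius of a place
$\pi\notin S'$. Hence there is a $d\in L^\times$ which has these square
classes at all places of $S'$ and, outside $S'$, has odd valuation exactly
at $\pi$.

By Lemma~\ref{lemm:local}, the Kummer images of $E_i$ are the local
conditions defining $\Sel_i(W_i)$ at all places other than $\pi$. (For
$v\in Z$, the group $d\otimes M$ is the unramified subgroup; for $v\mid2$ we
use that $t$ is close to $O$.) At $\pi$ the Kummer image is $d\otimes M$.

A class in $\Sel_2(E_i)$ becomes trivial at $\pi$ after subtracting a unique
element of $d\otimes M\subset\Sel_2(E_i)$. It then lies in $\Sel_i(W_i)$.
Conversely, $\xi_i$ is orthogonal to $d\otimes M$ at all places other than
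$\pi$, hence at $\pi$. Being unramified at $\pi$, it is trivial there, and
so belongs to $\Sel_2(E_i)$. This gives the formula.

In positive characteristic, the split multiplicative places of $E_i$ are
exactly those of $W_i$, with $n\equiv4\bmod8$. At any other bad place, $E_i$
is a nontrivial quadratic twist of a curve with good or split $I_{4e}$
reduction. Thus $(*)$ holds.
\end{proof}

\begin{rem}
Producing points on Kummer varieties by making Selmer groups of quadratic
twists small is Swinnerton-Dyer's method, as developed in \cite{ssd} and
\cite{hs}; for the change of one local condition at a time see also
\cite{mr}. The results of \cite{ssd} and \cite{hs} assume finiteness of
$\Sha$, together with conditions on the $2$-torsion and the bad places which
can be lost in a finite extension. The parameter $t$ is what lets us treat
all $L$ at once.
\end{rem}

\section{Rational points}
\label{sect:points}

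We use the Birch and Swinnerton-Dyer conjecture in analytic rank one: if $E$
is an elliptic curve over a global function field $L$ and $L(E,s)$ has a
simple zero at $s=1$, then $E(L)$ has rank one. This is a theorem of Qiu
\cite[Section 1.2]{qiu}; in characteristic greater than $3$ it goes back to
Ulmer. Condition $(*)$ allows us to verify its hypothesis.

\begin{prop}
\label{prop:rank}
Let $E$ be an elliptic curve over a global function field $L$ of odd
characteristic, with $E[2]\subset E(L)$ and $\dim\Sel_2(E)=3$. Assume that
$(*)$ holds for some $\xi\in\Sel_2(E)$. Then
$\Sel_2(E)=\delta(E(L))$.
\end{prop}

\begin{proof}
Let $r$ be the sum of the rank of $E(L)$ and the corank of
$\Sha(E)[2^\infty]$. The Cassels--Tate pairing is alternating and
nondegenerate on $\Sha(E)[2^\infty]$ modulo its divisible subgroup
\cite[I.6]{milne}. So this finite quotient has even $2$-rank $2e$, and
$3=2+r+2e$. Hence $r=1$ and $e=0$. In particular, $\xi$ lifts to
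$\varprojlim\Sel_{2^n}(E)$.

Let $\cX$ be the minimal elliptic surface of $E$ over the constant field
$\F_Q$, and $\bar\cX$ its base change to $\bar\F_Q$. Let
$V\subset H^2(\bar\cX,\Q_2(1))$ be the orthogonal complement of the zero
section and the components of fibers. We recall three standard facts
(see \cite{tate}, \cite{groth}, \cite{ulmer}):
\begin{itemize}
\item $L(E,s)=\det(1-Q^{1-s}\Fr\mid V)$, as $E$ is nonconstant;
\item $\Br(\cX)=\Sha(E)$; by the Kummer sequence, $\dim V^{\Fr}=r$, and
restriction to the generic fiber gives a surjection
$H^2(\cX,\Z_2(1))\to\varprojlim\Sel_{2^n}(E)$;
\item for each place $v$, the restriction $\cX_v$ of $\cX$ to the completed
local ring has trivial Brauer group.
\end{itemize}
Choose $y\in H^2(\cX,\Z_2(1))$ mapping to $\xi$, and let $y_0\in V^{\Fr}$ be
its orthogonal projection. We claim that $y_0\cdot y_0\neq0$.

The zero section and a fiber span a unimodular lattice. For each reducible
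geometric fiber, the components missing the zero section span a root lattice,
and $y$ projects to the dual lattice tensored with $\Z_2$. Since
$y\cdot y\in\Z_2$, the number $-y_0\cdot y_0$ is congruent modulo $\Z_2$ to
the sum of the squares of these projections. Modulo $\Z_2$, each square
depends only on the class of the projection in the $2$-primary part of the
component group.

For type $I_n^*$ with $4\mid n$, the root lattice is $D_{n+4}$, and all
vectors of its dual have integral square. For type $I_n$, the class
$j\in\Z_2/n\Z_2$ contributes $j^2/n$. In the nonsplit case, Frobenius
invariance gives $2j=0$, and the contribution is integral since $4\mid n$.

Consider a split place $v$. By the third fact, $y$ is represented on $\cX_v$,
modulo any power of $2$, by a divisor. Up to vertical divisors and multiples
of the zero section, this is the section given by a point $P_v\in E(L_v)$
with $\delta(P_v)=\xi_v$. So $j$ is the class of the valuation of a Tate
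parameter of $P_v$. It is odd exactly when $\xi$ is ramified at $v$. Here
$n\equiv4\bmod8$, so the contribution is integral for even $j$ and congruent
to $1/n$ for odd $j$.

There are $\deg w_0$ geometric fibers above $w_0$. Altogether,
$$
-y_0\cdot y_0\equiv\frac{\deg w_0}{n_0}\pmod{\Z_2},
$$
where $I_{n_0}$ is the type at $w_0$. The right side has valuation $-1$,
which proves the claim.

Thus $V=\Q_2y_0\oplus y_0^\perp$. As $\dim V^{\Fr}=1$, Frobenius has no fixed
vector in $y_0^\perp$. Therefore $L(E,s)$ has a simple zero at $s=1$, and
$E(L)$ has rank one. Then $E(L)/2E(L)$ has dimension $3$, as required.
\end{proof}

\begin{rem}
The displayed congruence is Shioda's height formula \cite{shioda}, applied to
a class which is not yet known to be algebraic.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Take $t$ as in Proposition~\ref{prop:selmer}, and fix $\beta$. We have
$\xi_i\in\delta(E_i(L))$ for $i=1,2$. Over function fields this is
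Proposition~\ref{prop:rank}. Over number fields, $\Sha(E_i)[2]$ has dimension
at most $1$, and its dimension is even by (F), so it vanishes.

Halve a point of $E_i(L)$ with class $\xi_i$. Untwisting, we get a separable
point $x_i$ of $\cE_{\varphi_i^\beta(t)}$ such that
$$
\sigma(x_i)=\psi(\sigma)x_i+\xi_i(\sigma)
\qquad\text{for all }\sigma\in\Gal(L^{\rm sep}/L),
$$
where $\psi$ is the quadratic character of $d$. The sign $\psi(\sigma)$ is
the same for both $i$, and $(\xi_1,\xi_2)$ differs from
$(\alpha_1,\alpha_2)$ by $c\otimes(\tau,\tau)$. Hence the image $y_\beta$ of
$(x_1,x_2)$ in $Y_\beta$ satisfies $\sigma(y_\beta)=\alpha(\sigma)y_\beta$.
Both $y_1$ and $y_2$ lie over $t$, so $(y_1,y_2)$ is an $L$-point of the
twist of $Y$ by $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assertion (1) follows from Lemma~\ref{lemm:cyclic} and
Theorem~\ref{thm:twist}. Assertion (2) is Proposition~\ref{prop:no}.
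\end{proof}

\begin{rem}
The points $x_i$ have infinite order, so $(y_1,y_2)$ is a smooth point of
$Y$. In characteristic zero we may therefore replace $Y$ by an equivariant
resolution, and $f$ becomes smooth.
\end{rem}

\section{Applications}
\label{sect:appl}

Over a base of higher dimension, Theorem~\ref{thm:twist} gives examples which
acquire no pseudo-section under any extension of the ground field.

\begin{coro}
\label{coro:fp}
Let $p$ be an odd prime. There exist a smooth projective threefold $B_1$, a
projective morphism $X_1\to B_1$ and an elliptic curve $T$, all over
$\bar\F_p$, such that
\begin{enumerate}
\item if $C$ is a smooth projective curve over $\bar\F_p$ which dominates
$T$, then every morphism $C\to B_1$ lifts to $X_1$;
\item $X_1\to B_1$ has no pseudo-section over any algebraically closed field
$\Omega\supset\bar\F_p$.
\end{enumerate}
In particular, $X_1\times T\to B_1\times T$ has a section over every smooth
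curve which is not contained in a fiber of the projection to $T$, but has no
pseudo-section.
\end{coro}

\begin{proof}
Take $Y$ and $T$ as in Section~\ref{sect:family}, in characteristic $p$. By
\cite[Proposition 15]{serre}, there is a smooth complete intersection $B_1'$
of dimension $3$ over $\bar\F_p$ on which $G$ acts freely. Put $B_1=B_1'/G$
and $X_1=(Y\times B_1')/G$.

The data in (1) are defined over a finite field containing $k_0$. Let $L$ be
the function field of $C$ over it. Then $T(L)$ is infinite. The pullback of
$B_1'\to B_1$ to $C$ is unramified, hence locally cyclic, and
Theorem~\ref{thm:twist} gives the lift.

The variety $B_1'$ and its Frobenius twists have trivial Albanese variety,
and their second Betti number is $1$. As in Proposition~\ref{prop:no}, a
pseudo-section over $\Omega$ lies over a point $t\in T(\Omega)$. By
Lemma~\ref{lemm:phi}(3), the fiber of some $Y_\beta$ over $t$ is a surface
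$R$ as in Section~\ref{sect:kummer}. Lemma~\ref{lemm:section} gives an
equivariant rational map $(B_1')_n\dashrightarrow R$. By
Lemma~\ref{lemm:kummer} it is not dominant. The closure of its image is then
a $G$-fixed point or a $G$-stable rational curve, which the same lemma
excludes.
\end{proof}

Over number fields, Theorem~\ref{thm:main} remains conditional. We used (F)
only to find a point of infinite order on curves with full rational
$2$-torsion and $2$-Selmer group of dimension $3$. Over $\Q$, a theorem
providing such a point has recently been announced (see \cite{cts} for the
statement and its use in Swinnerton-Dyer's method). Our argument needs it
over every finite extension of $K$.

Our fibers have dimension five, and the construction says nothing about
pencils of curves of genus one, the case emphasized in \cite{ghms-jumps}. It
is natural to ask for the smallest relative dimension in which arithmetic
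surjectivity does not force a pseudo-section.

\end{document}
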